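\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\U}{e^{it\Delta}}

\begin{document}

\title{Carleson's problem for $L^p$ and H\"older data in $\mathbb{R}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp $L^p\to L^p$ estimates for the Schr\"odinger maximal function in $\R^2$ for $1\le p\le p_0$, where $p_0>2$ is an absolute constant. They determine how many derivatives in $L^p$ compactly supported data need for almost everywhere convergence: $\frac4{3p}-\frac13$ for $p\le2$, and $\frac1{12}+\frac1{2p}$ for $2\le p\le p_0$. In particular, the critical H\"older exponent is strictly smaller than the critical Sobolev exponent $1/3$. We show that it is at least $4/15$.
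\end{abstract}

\maketitle

\section{Introduction}

Write $e(a)=e^{2\pi ia}$, and normalize time so that the free Schr\"odinger evolution on $\R^2$ is
\[
\U f(x)=\int e(x\cdot\xi+t|\xi|^2)\widehat f(\xi)\,d\xi .
\]
Put
\[
s_*(p)=\max\Big\{\frac4{3p}-\frac13,\ \ \frac1{12}+\frac1{2p},\ \ \frac4{15}\Big\}.
\]
The three terms are the largest for $p$ in $[1,2]$, $[2,30/11]$ and $[30/11,\infty]$ respectively. Our main result is the following.

\begin{theorem}\label{max}
There is $p_0\in(2,30/11]$ such that, for $1\le p\le p_0$ and $\eps>0$,
\begin{equation}\label{main}
\big\|\sup_{0<t\le R}|\U f|\big\|_{L^p(B(0,R))}\le C_\eps R^{s_*(p)+\eps}\|f\|_p
\end{equation}
whenever $R\ge1$ and $\operatorname{supp}\widehat f\subset B(0,1)$. The exponent $s_*(p)$ cannot be lowered.
\end{theorem}

Carleson \cite{C} asked how smooth $f$ must be in order that $\U f\to f$ almost everywhere as $t\to0$. He considered compactly supported H\"older functions on the line, but most later work concerns the spaces $H^s$. On the line the answer is $s\ge1/4$ \cite{C,DK}. In the plane, Lee \cite{Lee} proved that $s>3/8$ suffices. Du and Li \cite{DL} recovered this from an $L^2\to L^p$ estimate for $p\le3.2$, and conjectured that
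\begin{equation}\label{DGL}
\big\|\sup_{0<t\le R}|\U f|\big\|_{L^3(B(0,R))}\le C_\eps R^{\eps}\|f\|_2
\end{equation}
for data of unit frequency. Du, Guth and Li \cite{DGL} proved \eqref{DGL}; by scaling it holds for all $\widehat f$ supported in a fixed ball. It gives convergence for $s>1/3$, and Bourgain \cite{B16} showed that $s\ge1/3$ is necessary. Higher dimensions were settled by Du and Zhang \cite{DZ}, and the endpoint $H^{1/3}(\R^2)$ in \cite{OA1}.

These results leave open the question for H\"older data. As far as we know, the best sufficient condition in the plane was the one inherited from $H^{1/3}$. Data in $L^p$-Sobolev spaces were studied by Pan, Sun and Tan \cite{PST}, whose results for $p<2$ are sharp on the line, and in higher dimensions at $p=1$.

Let $P_\lambda$, $\lambda=1,2,4,\dots$, be inhomogeneous Littlewood--Paley projections, and let $B^s_p$ be the space with norm $\sup_\lambda\lambda^s\|P_\lambda f\|_p$. For $0<s<1$, $B^s_\infty$ is the H\"older space $C^s$. Let $s(p)$ be the infimum of those $s>0$ for which $\U f\to f$ almost everywhere for every compactly supported $f\in B^s_p(\R^2)$. The Sobolev spaces $W^{s,p}$ give the same number, and $s(p)$ is non-increasing in $p$.

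\begin{theorem}\label{conv}
We have $s(p)\ge s_*(p)$ for $1\le p\le\infty$, with equality for $1\le p\le p_0$. In particular, the critical H\"older exponent satisfies
\[
\frac4{15}\le s(\infty)\le\frac1{12}+\frac1{2p_0}<\frac13 .
\]
\end{theorem}

We do not determine $s(p)$ for all $p$. Our $p_0$ comes from a compactness argument and is not explicit. The examples in Section \ref{lower} suggest the full answer.

\begin{conjecture}
One may take $p_0=30/11$. Consequently $s(\infty)=4/15$.
\end{conjecture}

Theorem \ref{max} comes from a weighted estimate. A finite $1$-separated set $X\subset\R^3$ is a \emph{$\gamma$-set}, where $\gamma\ge1$, if every ball of radius $r\ge1$ contains at most $\gamma r^2$ of its points. Given $X$, $R$ and $\eps$, set
\[
\cN(y)=R^{-3/2}\sup_{|\xi|\le3}\#\big\{(x,t)\in X:\ |x-y+2t\xi|\le R^{1/2+\eps}\big\}.
\]
Let $P$ be a smooth Fourier multiplier equal to $1$ on $B(0,1)$ and supported in $B(0,2)$.

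\begin{theorem}\label{weight}
There is $c_0\in(0,1)$ such that, for every $\eps>0$, every $\gamma$-set $X\subset B(0,R)\times[0,R]$ and every $f\in L^2(\R^2)$,
\[
\sum_{(x,t)\in X}|\U Pf(x)|^2\le C_{\eps,\gamma}R^{\frac23+\eps}\int|f(y)|^2\big(\cN(y)+R^{-1}\big)^{c_0}dy .
\]
\end{theorem}

Thus the exponent $1/3$ can only be attained by waves that travel along tubes nearly filled by $X$. The Kakeya maximal inequality shows that few points $y$ emit such tubes.

To prove Theorem \ref{weight} we use the broad--narrow method \cite{BG} in the form given in \cite{DZ}, with weights as in \cite{CIW}. The main point is a power saving in the $3$-broad case, Proposition \ref{MP}. A set for which no saving occurs must almost attain equality in the Loomis--Whitney inequality at every scale. We show that it has no gaps between scales, and then contradict Bourgain's projection theorem. The reduction to Loomis--Whitney is modelled on \cite{BCT,G15}, and the use of a projection theorem on blocks of scales on \cite{KS}. For another use of such incidence theorems in restriction theory, see \cite{WW}.

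We write $A\lessapprox B$ if $A\le C_\eps R^\eps B$ for all $\eps>0$. A term is \emph{negligible} if it decays faster than any power of $R$. Exponents $O(1)$ are absolute constants.

\section{Weighted Estimate Implies Maximal Estimate}

Here we assume Theorem \ref{weight} and prove \eqref{main} and the upper bounds in Theorem \ref{conv}. Let $F^*_\delta(\theta)$ be the largest average of $|F|$ over a unit tube of radius $\delta$ and direction $\theta$. The Kakeya maximal theorem in $\R^3$ \cite{OA2} states that
\begin{equation}\label{kak}
\|F^*_\delta\|_{L^3(S^2)}\le C_\eps\delta^{-\eps}\|F\|_{L^3(\R^3)} .
\end{equation}
It is used only in the next lemma.

\begin{lemma}\label{nik}
In the setting of Theorem \ref{weight}, $\|\cN\|_3^3\lesssim_{\eps,\gamma}R^{3/2+O(\eps)}$.
\end{lemma}

\begin{proof}
Put $w=R^{1/2+\eps}$ and $F(z)=w^{-2}\#(X\cap B(z,10w))$. Then $F\lesssim1$ and $\int F^3\lesssim\int F\lesssim wR^2$. For $w\le T\le R$ let
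\[
M_TF(y)=\sup_{|\xi|\le3}\frac1{w^2T}\int_T^{2T}\int_{|x-y+2t\xi|\le w}F(x,t)\,dx\,dt .
\]
The map $(x,t)\mapsto(x/t,1/t)$ takes lines through $(y,0)$ to lines of direction $(y,1)$. As in \cite{Tao}, after scaling by $T$ and localizing to cubes of side $O(T)$, \eqref{kak} therefore gives $\|M_TF\|_3^3\lessapprox T^{-1}\|F\|_3^3$.

The points of $X$ with $T\le t\le2T$ contribute $O(R^{-3/2}wT\,M_TF)$ to $\cN$. The cube of the $L^3$ norm of this function is $\lessapprox R^{3\eps}wR$. The points with $t\le w$ contribute $O(R^{-3/2}w^2)$, and only for $|y|\lesssim R$. Sum over dyadic $T$.
\end{proof}

Define $p_1>2$ by $1-2/p_1=c_0/3$. Above each unit square meeting $B(0,R)$, choose a point of $B(0,R)\times[0,R]$ at which $|\U Pf|$ is nearly maximal. These points form $O(1)$ many $O(1)$-sets. The part of $f$ outside $B(0,CR)$ is negligible. Hence Theorem \ref{weight}, H\"older's inequality and Lemma \ref{nik} give
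\begin{equation}\label{p1}
\big\|\sup_{0<t\le R}|\U Pf|\big\|_{L^2(B(0,R))}\lessapprox R^{\frac13+\frac{c_0}4}\|f\|_{p_1}=R^{\frac{13}{12}-\frac3{2p_1}}\|f\|_{p_1}.
\end{equation}
Both \eqref{p1} and \eqref{DGL} are $L^p\to L^q$ bounds with exponent $\frac1{12}+\frac1{2p}+\frac2q-\frac2p$. So is the case $p=q=2$, which follows from \eqref{DGL}. Linearizing the supremum and interpolating, we obtain \eqref{main} for $2\le p\le p_0$, with some $p_0>2$.

The kernel of $\U P$ is $O((1+|x|)^{-1})$ uniformly in $t$. This gives \eqref{main} for $p=1$, and interpolation gives it for $1<p<2$.

Now let $f\in B^s_p$ have compact support, with $p\le p_0$ and $s>s_*(p)$, and fix a ball $B$. If $\lambda$ is large and $C/\lambda\le t\le1$, then $\U P_\lambda f=O(\lambda^{-10})$ on $B$, by integration by parts in the kernel. For $t\le C/\lambda$ we rescale and use \eqref{main}. Hence
\[
\sum_\lambda\big\|\sup_{0<t<1}|\U P_\lambda f|\big\|_{L^p(B)}<\infty .
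\]
Each $\U P_\lambda f$ converges uniformly as $t\to0$, so $\U f\to f$ almost everywhere. Thus $s(p)\le s_*(p)$.

\begin{remark}
The strict inequality $s(\infty)<1/3$ does not need \eqref{kak}. With Wolff's $L^{5/2}$ estimate \cite{W} in its place, the proof of Lemma \ref{nik} bounds the average of $\cN$ over $B(0,CR)$ by $R^{-1/10+O(\eps)}$. This is enough for bounded $f$.
\end{remark}

\section{Properties of $L(X,\tau)$}

A \emph{cap} is a disc in a fixed bounded part of the frequency plane. Put $v(\xi)=(-2\xi,1)$. For a finite set $X\subset\R^3$ and a set $\tau$ of frequencies, define
\[
L(X,\tau)=\sup\Big\{\sum_{(x,t)\in X}|\U f(x)|^2:\ \operatorname{supp}\widehat f\subset\tau,\ \|f\|_2\le1\Big\}.
\]
This is the norm of the positive semidefinite matrix $\int_\tau e((z-z')\cdot(\xi,|\xi|^2))\,d\xi$, where $z,z'\in X$. So $L$ is monotone and subadditive in each argument, is invariant under translations of $X$, and satisfies $L(X,\tau)\le|\tau|\,\#X$. Let $L_r(X,\tau)$ be the maximum of $L(X\cap B,\tau)$ over balls $B$ of radius $r$.

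We say that $X$ is \emph{$h$-large for $\tau$} if $L(Y,\tau)\ge h\,\#Y$ for every $Y\subset X$.

\begin{lemma}\label{split}
Let $X$ be $h$-large for $\tau$, and let $\tau\subset\tau_1\cup\dots\cup\tau_m$. Then some subset of $X$ with at least $\#X/2m$ points is $(h/2m)$-large for some $\tau_i$.
\end{lemma}

\begin{proof}
Let $Z_i\subset X$ be maximal with $L(Z_i,\tau_i)\le(h/2m)\#Z_i$. By subadditivity, $X\setminus Z_i$ is $(h/2m)$-large for $\tau_i$. If all these complements had fewer than $\#X/2m$ points, then $Y=\bigcap Z_i$ would satisfy $L(Y,\tau)\le h\#X/2<h\#Y$.
\end{proof}

\begin{lemma}\label{cube}
If $X$ is a $\gamma$-set in a ball of radius $R$ and $\tau$ is a cap, then $L(X,\tau)\lessapprox(\gamma^2\#X)^{1/3}$.
\end{lemma}

\begin{proof}
Let $\pi_\xi(x,t)=x+2t\xi$. The number of pairs $z,z'\in X$ with $|\pi_\xi z-\pi_\xi z'|\le1$, averaged over $|\xi|\le1$, is
\[
\lesssim\sum_{z,z'}(1+|z-z'|)^{-2}\lessapprox\gamma\,\#X .
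\]
So for some $\xi$ there is a subset $X'$, containing half of $X$, such that $\pi_\xi$ maps $\lessapprox\gamma$ of its points into each unit disc. By Galilean invariance, Bernstein's inequality in $x$ and \eqref{DGL}, we get $\sum_{X'}|\U f|^3\lessapprox\gamma\|f\|_2^3$. Repeat on the remainder $O(\log R)$ times, and apply H\"older's inequality.
\end{proof}

If $\chi$ is a bump function adapted to a cap with center $\xi_0$ and radius $\sigma$, then integration by parts gives
\begin{equation}\label{kernel}
\Big|\int e(x\cdot\xi+t|\xi|^2)\chi(\xi)\,d\xi\Big|\lesssim_N\sigma^2\Big(1+\frac{|x+2t\xi_0|}{\sigma^{-1}+\sigma|t|}\Big)^{-N}.
\end{equation}

\begin{lemma}\label{step}
Let $\tau$ have center $\xi_0$ and radius $\sigma$, and let $\sigma^{-1}\lesssim w\le w'\lesssim\min(w/\sigma,R)$. Let $X$ be $1$-separated. Suppose that the part of $X$ in any tube of radius $w$, length $w'$ and direction $v(\xi_0)$ can be covered by $\lambda\ge1$ balls of radius $w$. Then
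\[
L_{w'}(X,\tau)\lessapprox\lambda\,L_w(X,2\tau).
\]
\end{lemma}

\begin{proof}
We may assume that $X$ is a nonempty subset of $B(0,w')$. Take $\chi=1$ on $\tau$, supported in $2\tau$. For each lattice $w$-cube $Q$ meeting $X$, with center $(x_Q,t_Q)$, let $D_Q=B(x_Q+2t_Q\xi_0,R^\eps w)$. By \eqref{kernel}, $\U f$ agrees on $Q$ with $\U\chi(D)(1_{D_Q}f)$ up to a negligible error. The discs $D_Q$ overlap at most $O(R^{2\eps}\lambda)$ times, so we may sum over $Q$. The errors are absorbed because $L_w(X,2\tau)\gtrsim\sigma^2$.
\end{proof}

\section{Main Proposition}

Three caps are \emph{$\nu$-transverse} if $|\det(v(\xi_1),v(\xi_2),v(\xi_3))|\ge\nu$ for all $\xi_j\in\tau_j$.

\begin{proposition}\label{MP}
There is $c\in(0,1)$ with the following property. Let $R\ge1/c$, let $X$ be a $\gamma$-set in a ball of radius $R$, and let $\tau_1,\tau_2,\tau_3$ be $R^{-c}$-transverse caps. If $X$ is $h$-large for each $\tau_j$, then
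\[
h\,\#X\le\gamma^{2/3}R^{2/3-c}.
\]
\end{proposition}

This is proved in Sections \ref{structure}--\ref{end}. In the rest of this section we deduce Theorem \ref{weight} from it.

\begin{corollary}\label{broad}
Let $2\le r,K\le R^{O(1)}$, and let $Z\subset\R^2\times[-r,r]$ be a $\gamma$-set. Let $\widehat f_j$ be supported in caps of radius $2/K$ whose doubles are $K^{-2}$-transverse. Then
\[
\sum_{z\in Z}\min_{j\le3}\sup_{B(z,K^3)}|\U f_j|^2\lessapprox K^{O(1)}\gamma^{2/3}r^{2/3-c}\sum_j\|f_j\|_2^2 .
\]
\end{corollary}

\begin{proof}
Enlarging $r$ if necessary, we may assume that $r\ge K^{3/c}$ and $r\ge1/c$. Localizing the data as in Lemma \ref{step}, we may assume that $Z$ lies in one ball of radius $r$, at the price of doubling the caps. Normalize $\sum\|f_j\|_2^2=1$. The solutions $u_j=\U f_j$ have bounded space-time frequency, so
\[
\sup_{B(z,K^3)}|u_j|^2\le\int|u_j(z+y)|^2\phi(y)\,dy
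\]
for a fixed $\phi\ge0$ with $\int\phi\lesssim K^9$. Hence the set of $z$ whose summand lies in $[a,2a]$ is $h$-large for all three caps, with $h\sim K^{-9}a$. Apply Proposition \ref{MP} for each of the $O(\log R)$ dyadic values of $a$ that matter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weight}]
Take $c_0=c/3$. By a dyadic decomposition we may assume that $\|f\|_2=1$ and that $f$ is supported in $\{\cN\le\theta\}$, where $\theta\ge R^{-1}$. We must bound the sum by $R^{2/3+\eps}\theta^{c_0}$. By Lemma \ref{cube} we may assume that $\theta<1$.

Fix $M$ large in terms of $\eps$. Enlarging $R$ by a bounded factor, suppose that $R=K^{2M}$ with $K$ a power of $2$. Using a smooth partition of unity, write $u=\U Pf=\sum u_\vartheta$ over the lattice squares $\vartheta$ of side $R^{-1/2}$. For a lattice square $\tau$ of side $\sigma=K^{-i}$, $0\le i\le M$, put $u_\tau=\sum_{\vartheta\subset\tau}u_\vartheta$. The \emph{cells} of $\tau$ are the preimages of the lattice $K^2$-cubes under
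\[
\Phi_\tau(x,t)=\big(\sigma(x+2t\xi_\tau),\ \sigma^2t\big),
\]
where $\xi_\tau$ is the center of $\tau$. Define
\[
F_\tau=\sum_{\text{cells }B}\#(X\cap3B)^{2/3}\,\|u_\tau\|_{L^6(B)}^2 .
\]
By Bernstein's inequality, $\sum_X|u|^2\lesssim K^{O(1)}\sum_{\sigma=1}F_\tau$, up to a negligible term. We omit such terms from now on.

Let $\tau'\subsetneq\tau$, let $B$ be a cell of $\tau$, and let $R^{\eps'}\le K^{1/2}$. If $R^{\eps'}B$ meets a cell $B'$ of $\tau'$, then $3B\subset3B'$. H\"older's inequality inside each $B'$ therefore gives
\begin{equation}\label{regroup}
\sum_B\#(X\cap3B)^{2/3}\|u_{\tau'}\|^2_{L^6(R^{\eps'}B)}\lesssim R^{\eps'}F_{\tau'} .
\end{equation}

Fix $\tau$ and a cell $B$, and consider the $K^2$ children $\tau'$ of $\tau$. Call a child significant if $\|u_{\tau'}\|_{L^6(B)}$ is at least $K^{-2}$ times the largest such norm. After parabolic rescaling by $\Phi_\tau$ there are two cases.

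\emph{Narrow case: the significant children lie within $100/K$ of a line.} The $\ell^2$ decoupling theorem for the parabola \cite{BD}, applied on planar slices as in \cite[Section 9]{G18} and \cite{DZ}, gives
\[
\|u_\tau\|_{L^6(B)}^2\lessapprox\sum_{\tau'}\|u_{\tau'}\|^2_{L^6(R^{\eps'}B)}
\]
for any $\eps'>0$. By \eqref{regroup}, the narrow cells contribute $\lessapprox\sum_{\tau'}F_{\tau'}$ to $F_\tau$.

\emph{Broad case.} Otherwise three significant children satisfy the transversality hypothesis of Corollary \ref{broad}, and $\|u_\tau\|_{L^6(B)}\le K^4\min_j\|u_{\tau_j}\|_{L^6(B)}$. There are $K^{O(1)}$ such triples. The $L^2$-preserving rescaling multiplies $\|\cdot\|_6^2$ by $\sigma^{-2/3}$, and the relevant times become $O(r)$, where $r=R\sigma^2$.

The preimage under $\Phi_\tau$ of a ball of radius $\rho\ge1$ contains $O(\sigma^{-3}\rho^2)$ points of $X$. Hence the centers of the rescaled cells with $\#(X\cap3B)\sim m$ form a $\gamma'$-set with $\gamma'\sim K^4\sigma^{-3}/m$. By Corollary \ref{broad}, the broad cells among these contribute
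\[
\lessapprox K^{O(1)}m^{2/3}\sigma^{2/3}(\sigma^{-3}/m)^{2/3}r^{2/3-c}\|u_\tau(0)\|_2^2=K^{O(1)}R^{2/3}r^{-c}\|u_\tau(0)\|_2^2 .
\]
There are $O(\log R)$ dyadic values of $m$. Altogether,
\[
F_\tau\lessapprox\sum_{\tau'}F_{\tau'}+K^{O(1)}R^{2/3}r^{-c}\|u_\tau(0)\|_2^2 .
\]

Iterate this inequality until $r\le\theta^{-1/3}$. At that level $\tau$ contains $r$ squares $\vartheta$, so Cauchy--Schwarz and \eqref{regroup} give $F_\tau\lesssim r\sum_{\vartheta\subset\tau}F_\vartheta$. Thus
\[
\sum_X|u|^2\lessapprox K^{O(1)}\Big(R^{2/3}\theta^{c/3}+\theta^{-1/3}\sum_\vartheta F_\vartheta\Big).
\]

Finally, let $B$ be a cell of $\vartheta$ such that $3B$ meets $X$. By \eqref{kernel}, $u_\vartheta$ is negligible on $B$ unless the axis of $B$ passes within $K^3R^{1/2}$ of $\operatorname{supp}f\times\{0\}$. In that case $\#(X\cap3B)\lesssim\theta R^{3/2}$, if $M$ is large. The same kernel bound gives
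\[
\sum_B\|u_\vartheta\|_{L^6(B)}^2\lesssim K^{O(1)}R^{-1/3}\|u_\vartheta(0)\|_2^2 .
\]
Hence $\sum F_\vartheta\lesssim K^{O(1)}R^{2/3}\theta^{2/3}$. Since $K^{O(1)}\le R^{\eps/2}$, the proof is complete.
\end{proof}

\section{Structure of Extremal Sets}\label{structure}

Suppose that Proposition \ref{MP} is false. Then there is a sequence of examples with $R\to\infty$, with $R^{-o(1)}$-transverse caps, and with $h\#X\ge\gamma^{2/3}R^{2/3-o(1)}$. In Sections \ref{structure}--\ref{end}, $A\lessapprox B$ means $A\le R^{o(1)}B$ along this sequence, and $\approx$ means the inequality in both directions.

\begin{lemma}\label{uniform}
After passing to a subsequence, shrinking $X$ and changing the caps, we may assume the following. We have $\gamma\approx1$ and $\#X\approx R^2$. The caps are $R^{-o(1)}$-transverse and have radius $R^{-o(1)}$. The set $X$ is $h$-large for each of them, with $h\gtrapprox R^{-4/3}$. There is a non-decreasing $3$-Lipschitz function $n$ on $[0,1]$, with $n(0)=0$, $n(1)=2$ and $n(s)\le2s$, such that uniformly for $0\le s\le s'\le1$:
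\begin{enumerate}
\item[(a)] the part of $X$ in a ball of radius $R^{s'}$ is covered by $\lessapprox R^{n(s')-n(s)}$ balls of radius $R^s$;
\item[(b)] for $\xi\in3\tau_j$, the part of $X$ in a tube of radius $R^s$, length $R^{s'}$ and direction $v(\xi)$ is covered by $\lessapprox R^{(n(s')-n(s))/3}$ balls of radius $R^s$;
\item[(c)] $L_{R^s}(X,\tau_1)\gtrapprox R^{n(s)/3}$.
\end{enumerate}
The transversality also holds for the dilated caps $3\tau_j$.
\end{lemma}

\begin{proof}
Fix $M$ and put $b=\lceil R^{1/M}\rceil$. By Lemma \ref{split} we may assume that $\tau_j$ has radius $1/b$, losing a factor $b^{O(1)}$ in $h$ and in $\#X$. Let $v_j$ be the direction of its center. Use coordinates in the basis $v_1,v_2,v_3$; they distort distances by a factor $\approx1$.

For $\mathbf i\in\{0,\dots,M\}^3$, consider the grid of boxes with sides $b^{i_1},b^{i_2},b^{i_3}$. We pass to a subset of $X$ of size $\approx\#X$ in which every nonempty box of shape $\mathbf i$ has $\approx m(\mathbf i)$ points. To do so, first keep the points whose boxes have the most popular list of dyadic cardinalities. Then repeatedly delete any box that retains less than a suitable negative power of $\log R$ of its points. This second step removes at most half of the points.

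Put $N_i=m(i,i,i)$ and $\lambda_{j,i}=m((i,i,i)+e_j)/N_i$. A nonempty cube of side $b^{i+1}$ has $\approx N_{i+1}/N_i$ nonempty children. Each row of children parallel to $v_j$ contains either none of them or $\approx\lambda_{j,i}$. Counting one coordinate at a time gives
\begin{equation}\label{LW}
\lambda_{1,i}\lambda_{2,i}\lambda_{3,i}\lessapprox N_{i+1}/N_i .
\end{equation}
Repeated use of Lemma \ref{step} gives, for $1\le i\le M$,
\begin{equation}\label{chain}
h\#X\le L(X,\tau_j)\lessapprox L_{b^i}(X,2^M\tau_j)\prod_{i\le k<M}\lambda_{j,k} .
\end{equation}
Take $i=1$, use $L_b\lesssim b^3$, and multiply over $j$. By \eqref{LW},
\[
\gamma^2R^2\lessapprox b^{O(1)}\#X\lesssim b^{O(1)}\gamma R^2 .
\]
So $\gamma$ and $R^2/\#X$ are $\lessapprox b^{O(1)}$. Lemma \ref{cube} and \eqref{chain} now yield
\[
\prod_{k\ge i}\lambda_{j,k}\gtrapprox b^{-O(1)}(N_M/N_i)^{1/3}\qquad(j=1,2,3).
\]
By \eqref{LW}, the reverse inequalities also hold up to a factor $b^{O(1)}$. Dividing, we get
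\[
\prod_{i\le k<i'}\lambda_{j,k}\lessapprox b^{O(1)}(N_{i'}/N_i)^{1/3}.
\]
Inserting this in \eqref{chain} gives $L_{b^i}(X,2^M\tau_1)\gtrapprox b^{-O(1)}N_i^{1/3}$.

A tube of radius $b^i$ and length $b^{i'}$, with direction within $O_M(1/b)$ of $v_j$, meets $\lessapprox\prod_{i\le k<i'}\lambda_{j,k}$ nonempty cubes of side $b^i$. This follows by descending one level at a time.

Now replace $\tau_j$ by $2^M\tau_j$ and let $M\to\infty$ sufficiently slowly. Along a subsequence, $\log_RN_{\lfloor sM\rfloor}$ converges uniformly to a function $n(s)$. All the assertions follow.
\end{proof}

Narrow caps give a saving.

\begin{lemma}\label{narrow}
Fix $t_0>0$. If $t_0\le t\le s\le1$ and $\omega$ is a cap of radius $\sim R^{-t}$ centered in $3\tau_1$, then
\[
L_{R^s}(X,\omega)\lessapprox R^{n(s)/3-2t/3}.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{step} at most $1/t_0$ times, using (b), to descend from scale $R^s$ to scale $R^t$. At that scale, $L\lessapprox R^{-2t}R^{n(t)}$. The resulting exponent is $n(s)/3+2n(t)/3-2t$, and $n(t)\le2t$.
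\end{proof}

Next we show that $X$ has no gaps between scales.

\begin{lemma}\label{gap}
There is $\alpha\in[1,2]$ such that $\{s:|n'(s)-\alpha|<\eta\}$ has positive measure for every $\eta>0$.
\end{lemma}

\begin{proof}
Call $s>0$ a \emph{growth point} if $n(s')<n(s)$ for all $s'<s$. We claim that at a growth point
\begin{equation}\label{two}
n(s)-n(s-t)\ge t\qquad(0<t<s/2).
\end{equation}
Fix $0<\eps<t/2$. By (c), for some part $X_0$ of $X$ in a ball of radius $R^s$, the matrix
\[
\mathcal K(z,z')=\int e\big((z-z')\cdot(\xi,|\xi|^2)\big)\chi(\xi)\,d\xi,\qquad z,z'\in X_0,
\]
has norm $\gtrapprox R^{n(s)/3}$. Here $\chi\ge1_{\tau_1}$ is a bump function supported in $2\tau_1$.

Cut $X_0$ into dyadic cubes of side $\sim R^{s-\eps}$. By Lemma \ref{cube} and (a), the pairs of equal or adjacent cubes contribute $\lessapprox R^{n(s-\eps)/3}$ to the norm. This is smaller than $R^{n(s)/3}$ by a power of $R$.

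For the other pairs, subdivide into dyadic cubes of side $\sim R^{s-t}$. By (a), $\lessapprox R^{n(s)-n(s-t)}$ of these meet $X_0$. Let $Q,Q'$ be two of them at distance $\gtrsim R^{s-\eps}$. The block of $\mathcal K$ on $Q\times Q'$ is negligible unless their time separation is $\gtrsim R^{s-\eps}$. In that case the stationary point of the phase varies by $O(R^{\eps-t})$ over $Q\times Q'$. Since $2t<s$, integration by parts restricts $\xi$ to a single cap $\omega$ of radius $R^{2\eps-t}$, up to a negligible error. By Lemma \ref{narrow}, the block has norm
\[
\lessapprox L(X\cap Q,\omega)^{1/2}L(X\cap Q',\omega)^{1/2}\lessapprox R^{n(s-t)/3-2(t-2\eps)/3}.
\]
Therefore
\[
\frac{n(s)}3\le n(s)-n(s-t)+\frac{n(s-t)}3-\frac{2(t-2\eps)}3 .
\]
Letting $\eps\to0$ proves \eqref{two}.

By \eqref{two}, $n'(s)>0$ implies $n'(s)\ge1$. Suppose that $n'(s_0)=0$ for some $s_0\in(0,1/2)$, and let $s_1$ be the largest number with $n(s_1)=n(s_0)$. Then $s_1<1$, and the left derivative of $n$ at $s_1$ is zero. So \eqref{two} fails at $s_1$ for some $t<s_1/2$. By continuity it fails at all nearby points. But there are growth points arbitrarily close to $s_1$ on the right, a contradiction.

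Thus $n'\ge1$ almost everywhere on $(0,1/2)$. Since $n(1/2)\le1$, we have $1\le n'\le2$ on a set of positive measure, and the lemma follows by compactness.
\end{proof}

\section{Discretized Projections}

Let $|A|_\delta$ denote the $\delta$-covering number of $A$. We use Bourgain's projection theorem \cite{B10}, in the form proved by He \cite[Theorem 1]{He}.

\begin{theorem}\label{proj}
For $\beta\in(0,2)$ and $\kappa\in(0,1]$ there is $\eps=\eps(\beta,\kappa)\in(0,1)$ such that the following holds for small dyadic $\delta$. Let $A\subset B(0,10)\subset\R^2$ satisfy
\[
\delta^{-\beta+\eps}\le|A|_\delta\le\delta^{-\beta-\eps},\qquad |A\cap B(y,\rho)|_\delta\le\delta^{-\eps}\rho^\kappa|A|_\delta\quad(y\in\R^2,\ \rho\ge\delta).
\]
Let $\mathcal B$ be the set of $\theta\in[-1,1]$ for which some $A'\subset A$ has
\[
|A'|_\delta\ge\delta^\eps|A|_\delta\quad\text{and}\quad|\{y_2-\theta y_1:y\in A'\}|_\delta\le\delta^{-\beta/2-\eps}.
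\]
Then $\mathcal B$ carries no probability measure $\nu$ with $\nu(I)\le\delta^{-2\eps}|I|^\kappa$ for all intervals $I$ of length at least $\delta$.
\end{theorem}

By Frostman's lemma, $\mathcal B$ can then be covered by dyadic intervals $I$ of length at least $\delta$ with $\sum|I|^\kappa\le\delta^\eps$. We call this a \emph{$(\kappa,\eps)$-cover}. Its intervals have length at most $\delta^\eps$.

With $\alpha$ from Lemma \ref{gap}, fix
\[
\beta=\frac{2\alpha}3,\quad\kappa_1=\frac14,\quad\eps_1=\eps(\beta,\kappa_1),\quad\kappa_2=\frac{\eps_1}8,\quad\eps_2=\eps(\beta,\kappa_2),
\]
and let $\eta>0$ be much smaller than $\eps_1$ and $\eps_2$.

From now on, cubes, lines and distances in $\R^3$ refer to coordinates in the basis $v_1,v_2,v_3$. For $\xi\in3\tau_j$, the vector $v(\xi)$ has coordinates $e_j+o(1)$.

Let $\ell$ be a small negative power of $2$. Let $K\sim R^\ell$ be a power of $2$, and put $\delta=1/K$. For $1\le i\le1/\ell$, set
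\[
N(i)=R^{n(i\ell)-n((i-1)\ell)} .
\]
For a lattice cube $Q$ of side $K^i$, let $P(Q)$ be the set of centers of those subcubes of side $K^{i-1}$ that meet $X$, rescaled so that $Q$ is the unit cube. By (a), $\#P(Q)\lessapprox N(i)$. By (b), for $\xi\in3\tau_j$, a $10\delta$-tube of direction $v(\xi)$ contains $\lessapprox N(i)^{1/3}$ points of $P(Q)$. A point $p\in P(Q)$ is \emph{$\xi$-rich} if the tube of this kind whose axis passes through $p$ contains at least $\delta^\eta N(i)^{1/3}$ points of $P(Q)$.

Call the index $i$ \emph{regular} if $|n(i\ell)-n(i\ell-t)-\alpha t|\le\eta\ell$ for $0\le t\le\ell$. By Lemma \ref{gap} and the Lebesgue density theorem, there is $\mu>0$ such that, for all small $\ell$, at least $4\mu/\ell$ indices are regular.

Fix $\xi_2\in2\tau_2$ and $\xi_3\in2\tau_3$. For $\xi\in2\tau_1$, define $\theta_2,\theta_3=o(1)$ by requiring that $v(\xi)$ be parallel to
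\[
v_1+\theta_2v(\xi_2)+\theta_3v(\xi_3).
\]
Then $\xi$ is an $O(1)$-Lipschitz function of $(\theta_2,\theta_3)$. For $j\in\{2,3\}$, call $\xi$ \emph{exceptional for $(Q,\xi_j)$} if at least $\delta^\eta N(i)$ points of $P(Q)$ are both $\xi$-rich and $\xi_j$-rich.

\begin{lemma}\label{block}
Let $i$ be regular, let $Q$ have side $K^i$, and let $k\in\{1,2\}$. For large $R$, the values of $\theta_2$ at the frequencies that are exceptional for $(Q,\xi_3)$ have a $(\kappa_k,\eps_k)$-cover. The same holds with the indices $2$ and $3$ interchanged.
\end{lemma}

\begin{proof}
Write $N=N(i)=\delta^{-\alpha+O(\eta)}$. Let $(y_1,y_2,y_3)$ be coordinates in the basis $v_1,v(\xi_2),v(\xi_3)$, and let $\pi(y)=(y_1,y_2)$. Let $A$ be the image under $\pi$ of the $\xi_3$-rich points. By richness,
\[
|A|_\delta\lessapprox\delta^{-\eta}N^{2/3}.
\]
Let $\rho=R^{-t}$ with $0\le t\le\ell$. By (a), (b) and regularity, the number of points of $P(Q)$ above a disc of radius $\rho$ is
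\[
\lessapprox NR^{-\frac23(n(i\ell)-n(i\ell-t))}\lessapprox\delta^{-\eta}\rho^{2/3}N .
\]
Hence $|A\cap B(y,\rho)|_\delta\lessapprox\delta^{-2\eta}\rho^{2/3}N^{2/3}$.

Let $\xi$ be exceptional, and let $G$ be the set of points that are both $\xi$-rich and $\xi_3$-rich. Divide space into slabs $\Pi$ on which $y_2-\theta_2y_1$ lies in a $\delta$-interval. These are parallel to $v(\xi)$ and $v(\xi_3)$. Divide each slab into $\delta$-columns in each of these two directions, and let $a_\Pi$ and $b_\Pi$ be the numbers of columns meeting $G$. Then $\#(G\cap\Pi)\lesssim a_\Pi b_\Pi$. By richness, $\sum a_\Pi$ and $\sum b_\Pi$ are $\lessapprox\delta^{-\eta}N^{2/3}$.

Put $m=\delta^{5\eta}N^{2/3}$. The slabs with at most $m$ points of $G$ contain in total
\[
\lesssim m^{1/2}\sum_\Pi(a_\Pi b_\Pi)^{1/2}\lessapprox\delta^{3\eta/2}N
\]
points of $G$, which is less than half of $G$. The other slabs number $\lessapprox\delta^{-5\eta}N^{1/3}$. Let $A'$ be the image under $\pi$ of the part of $G$ in them. Since each column contains $\lessapprox N^{1/3}$ points,
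\[
|A'|_\delta\gtrapprox\delta^\eta N^{2/3},\qquad|\{y_2-\theta_2y_1:y\in A'\}|_\delta\lessapprox\delta^{-5\eta}N^{1/3}.
\]
So if an exceptional $\xi$ exists, then $A$ satisfies the hypotheses of Theorem \ref{proj}, and every exceptional $\xi$ has $\theta_2\in\mathcal B$.
\end{proof}

\section{Proof of Proposition \ref{MP}}\label{end}

Choose a power of two $\ell_0\ll\eta\mu$, so small that the count of regular indices holds for all $\ell\le\ell_0$. Let $\mathcal L$ be the finite set of powers of $2$ in $[\eps_2\ell_0/4,\ell_0]$. Cover each $\tau_j$ by dyadic squares $\omega$ of side $\sim R^{-\ell_0}$, with centers $\xi_\omega$. For $z\in X$ and a given $\ell$, let $Q_i(z)$ be the cube of side $K^i$ containing $z$, and let $p_i(z)\in P(Q_i(z))$ be the corresponding point.

Call $\omega$ \emph{good at $z$} if, for every $\ell\in\mathcal L$, the point $p_i(z)$ is $\xi_\omega$-rich for all but at most $\mu/\ell$ indices $i$.

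\subsection{Squares that are not good}
Fix $\omega$. Split the points at which it is not good according to an offending $\ell$ and the set of non-rich indices. There are $O_{\ell_0}(1)$ classes. For each class, apply Lemma \ref{step} at the levels $i\ge2$, with the cap of radius $\sim R^{-\ell}$ centered at $\xi_\omega$, and use the trivial bound at scale $K$. Level $i$ costs a factor $\lessapprox N(i)^{1/3}$, and each non-rich level saves $K^{-\eta}$. Since $\prod N(i)=R^2$, we get
\begin{equation}\label{bad}
L(\{z\in X:\omega\text{ is not good at }z\},\omega)\lessapprox R^{2/3-\eta\mu+O(\ell_0)} .
\end{equation}
There are $O(R^{2\ell_0})$ squares, and $X$ is $h$-large for $\tau_2$ and $\tau_3$. By subadditivity, all but $o(\#X)$ points of $X$ have both a good square $\omega_2$ in the cover of $\tau_2$ and a good square $\omega_3$ in the cover of $\tau_3$.

\subsection{Good squares are exceptional}
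Fix $\ell\in\mathcal L$, $j\in\{2,3\}$, and squares $\omega_1,\omega_j$ in the covers of $\tau_1,\tau_j$. Consider the points $z$ for which at least $\mu/\ell$ indices $i$ have the following two properties:
\begin{itemize}
\item $p_i(z)$ is both $\xi_{\omega_1}$-rich and $\xi_{\omega_j}$-rich;
\item $\xi_{\omega_1}$ is not exceptional for $(Q_i(z),\xi_{\omega_j})$.
\end{itemize}
Count these points by descending through the cubes. At such an index there are at most $\delta^\eta N(i)$ choices for the next cube, and at any other index there are $\lessapprox N(i)$. So the number of these points is $\lessapprox R^{2-\eta\mu}$. Summing over all choices, we still get $o(\#X)$.

Remove these points, and those lacking a good $\omega_2$ or $\omega_3$. Call the remaining set $Y$, so that $\#Y\sim\#X$.

Fix $z\in Y$ and good squares $\omega_2,\omega_3$ at $z$. Use their centers to define $\theta_2$ and $\theta_3$. Let $\Theta(z)$ be the set of centers of the good squares at $z$ in the cover of $\tau_1$. There are at least $4\mu/\ell$ regular indices. So for each $\xi\in\Theta(z)$, each $\ell\in\mathcal L$ and each $j\in\{2,3\}$, some regular index $i$ makes $\xi$ exceptional for $(Q_i(z),\xi_{\omega_j})$. Lemma \ref{block} now has two consequences.
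\begin{enumerate}
\item[(i)] The $\theta_3$-values of $\Theta(z)$ are covered by dyadic intervals with lengths $\rho$ between $\sim R^{-\ell_0}$ and $\sim R^{-\eps_2\ell_0}$, at most $\rho^{-\kappa_2}$ of each length.
\item[(ii)] For each $\ell\in\mathcal L$, the $\theta_2$-values are covered by dyadic intervals with lengths $\rho'$ between $\sim R^{-\ell}$ and $\sim R^{-\eps_1\ell}$, at most $(\rho')^{-1/4}$ of each length.
\end{enumerate}

For each $\rho$ in (i), choose $\ell\in\mathcal L$ with $\rho\lesssim R^{-\ell}\lesssim\rho^{1/2}$, and use (ii) for this $\ell$. Then $(\rho')^{2/\eps_1}\lesssim\rho\lesssim\rho'$. So the products of intervals of lengths $\rho'$ and $\rho$ have diameter $O(\rho')$, and their number is at most
\[
(\rho')^{-1/4}\rho^{-\kappa_2}\lesssim(\rho')^{-1/2}.
\]
Put $t_0=\eps_1\eps_2\ell_0/4$. We conclude that the good squares at $z$ in the cover of $\tau_1$ lie in a union of disjoint dyadic squares $\Omega$ with sides $\rho'$, where $R^{-\ell_0}\lesssim\rho'\lesssim R^{-t_0}$, and that there are $\lessapprox(\rho')^{-1/2}$ squares of each side length. We may take each $\Omega$ to be a union of dyadic squares of the same size as the $\omega$.

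\subsection{Conclusion}
Let $u=\U f$ with $\operatorname{supp}\widehat f\subset\tau_1$ and $\|f\|_2=1$. Let $u_\Omega$ and $u_\omega$ be the sharp frequency projections of $u$. For $z\in Y$, Cauchy--Schwarz gives
\[
|u(z)|^2\lessapprox\sum_{\rho'}(\rho')^{-1/2}\sum_{\Omega\text{ of side }\rho'}|u_\Omega(z)|^2+R^{O(\ell_0)}\sum_{\omega\text{ not good at }z}|u_\omega(z)|^2 ,
\]
where $\Omega$ now ranges over all dyadic squares of side $\rho'$. Sum over $z\in Y$, using Lemma \ref{narrow} with $s=1$ for the first term and \eqref{bad} for the second. This yields
\[
L(Y,\tau_1)\lessapprox R^{2/3-t_0/6}+R^{2/3-\eta\mu/2}.
\]
But $L(Y,\tau_1)\ge h\#Y\gtrapprox R^{2/3}$. This contradiction proves Proposition \ref{MP}. \qed

\section{Lower Bounds}\label{lower}

Our building block is a pseudoconformal form of the lattice examples of \cite{B16,LR}; compare \cite{DG}. For the H\"older example we arrange many translates of it so that the initial data have essentially disjoint supports.

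\subsection{The building block}
Let $q$ be a large perfect square, and put $r=q^6$ and $D=q^5$. Fix $\psi\in C_c^\infty((-2,2))$ with $\psi\ge0$ and $\psi=1$ on $[-1,1]$. Set
\[
k_t(y)=\int e(y\xi+t\xi^2)\psi(\xi)\,d\xi .
\]
This function decays rapidly for $|y|\ge8|t|$. For $|t|\ge1$, stationary phase gives
\[
k_t(y)=c_\pm|t|^{-1/2}e(-y^2/4t)\,\psi(-y/2t)+O(|t|^{-3/2}),
\]
with $c_\pm\ne0$ depending on the sign of $t$. Let $W=Aq^3$, where $A$ is a large constant, and define the solution $U(x,t)=a(x_1,t)\,b(x_2,t)$ by
\[
a(x_1,t)=\int e(x_1\xi+t\xi^2)\,W\psi(W(\xi-1))\,d\xi,\qquad b(x_2,t)=\sum_{j=1}^qk_t(x_2-jD).
\]
Then $|a(x_1,t)|=|k_{t/W^2}((x_1+2t)/W)|$. For $|t|\le2r$, this is $\gtrsim1$ when $|x_1+2t|\le100q^3$, and it decays rapidly in $|x_1+2t|/q^3$.

Consider the times $t_m=D^2/4m\in[r,2r]$, where $m$ is an integer, so that $m\sim q^4$. For $x_2\in[0,r]$,
\[
|b(x_2,t_m)|=|c_+|\,t_m^{-1/2}\Big|\sum_{j=1}^qe(2jmx_2/D)\Big|+O(qr^{-3/2}).
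\]
This is $\gtrsim r^{-1/3}$ if $\|2mx_2/D\|\le1/(10q)$, where $\|\cdot\|$ is the distance to $\mathbb Z$.

Consecutive times $t_m$ are at most $16q^2$ apart. So for each $x_1\in[-\frac72r,-\frac52r]$ there are $q$ consecutive values of $m$ with $|x_1+2t_m|\le100q^3$. The sets
\[
E_m=\{y\in\R/\mathbb Z:\|my\|\le1/(10q)\}
\]
have measure $1/(5q)$. If $0<|m-m'|\le q$, then $E_m\cap E_{m'}$ lies in $\{\|(m-m')y\|\le1/(5q)\}$. The latter set has measure $O(1/q)$ and consists of intervals longer than $1/m$. Hence $|E_m\cap E_{m'}|\lesssim q^{-2}$. By Cauchy--Schwarz, the union of $q$ consecutive sets $E_m$ has measure $\gtrsim1$.

We obtain a set $S\subset[-\frac72r,-\frac52r]\times[0,r]$ with $|S|\gtrsim r^2$, and for each $x\in S$ a time $t(x)\in[r,2r]$, such that
\begin{equation}\label{big}
|U(x,t(x))|\gtrsim r^{-1/3},\qquad|x_1+2t(x)|\le100q^3 .
\end{equation}

Next let $r\le R\le r^{5/4}$, and choose $T\sim R$ with $T\ge r$ and $D^2/4T\in\frac1q+\mathbb Z$. Weyl's inequality gives
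\[
\Big|\sum_{j\in I}e(j^2/q+\beta j)\Big|\lesssim(q\log q)^{1/2}
\]
for all intervals $I\subset[1,q]$ and all real $\beta$. By partial summation, $|b(x_2,-T)|\lessapprox(q/T)^{1/2}$. Therefore
\begin{equation}\label{flat}
|U(x,-T)|\lessapprox\frac{r^{7/12}}R\Big(1+\frac{|x_1-2T|}{Rr^{-1/2}}\Big)^{-N}\Big(1+\frac{|x_2|}R\Big)^{-N}.
\end{equation}

\subsection{Three examples}
Each example is a function $f$ with Fourier support in $B(0,4)$ that decays rapidly outside $B(0,CR)$. In each case $\sup_{0<t\le CR}|\U f|\gtrsim H:=r^{-1/3}$ on a subset of $B(0,CR)$ of measure $\gtrsim R^2$.

\emph{First example.} Take $R=r$ and $f=U(\cdot,0)$. Then $\|f\|_p\lesssim r^{2/(3p)}$, so
\[
HR^{2/p}/\|f\|_p\gtrsim R^{\frac4{3p}-\frac13}.
\]

\emph{Second example.} Take $R=r$ and $f=U(\cdot,-T)$. By \eqref{flat}, $\|f\|_p\lessapprox r^{-\frac5{12}+\frac3{2p}}$, so
\[
HR^{2/p}/\|f\|_p\gtrapprox R^{\frac1{12}+\frac1{2p}}.
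\]

\emph{Third example.} Take $R=r^{5/4}$ and
\[
f(x)=\sum_{0\le i,j<r^{1/4}}U(x-z_{ij},-T),\qquad z_{ij}=(ir+jr^{3/4},\ jr).
\]
The first coordinates of the $z_{ij}$ are distinct multiples of $r^{3/4}=Rr^{-1/2}$. So \eqref{flat} gives $\|f\|_\infty\lessapprox r^{-2/3}$ and $\|f\|_p\lessapprox R^{2/p}r^{-2/3}$.

Let $x\in S+z_{ij}$, and consider the time $T+t(x-z_{ij})$. The $(i,j)$ term is $\gtrsim H$ by \eqref{big}. The other terms are negligible there, because $r^{3/4}$ is much larger than $q^3=r^{1/2}$. The sets $S+z_{ij}$ are essentially disjoint, with total measure $\gtrsim R^2$. Thus
\[
HR^{2/p}/\|f\|_p\gtrapprox r^{1/3}=R^{4/15}.
\]

After a fixed dilation, these examples show that the exponent in \eqref{main} is optimal. This completes the proof of Theorem \ref{max}.

\subsection{Divergence}
Let $s<s_*(p)$, and take the example corresponding to $s_*(p)$. Multiply $H^{-1}f(Rx)$ by a fixed smooth cutoff equal to $1$ on a large ball; the part removed is negligible in every Schwartz seminorm. We obtain functions $f_R$, supported in one fixed ball, with $\|f_R\|_{B^s_p}\to0$. Their maximal functions $\sup_{0<t<1}|\U f_R|$ are $\gtrsim1$ on subsets of a fixed ball with measure $\gtrsim1$.

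If almost everywhere convergence held for all compactly supported data in $B^s_p$, then the maximal function would be finite almost everywhere for all such data. By Banach's continuity principle, the maximal operator would then be continuous in measure at $0$ on the functions in $B^s_p$ supported in our fixed ball. The functions $f_R$ rule this out. Hence $s(p)\ge s_*(p)$, and Theorem \ref{conv} is proved. \qed

\end{document}
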